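\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,parskip,hyperref}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\rmax}{\operatorname{\widetilde{max}}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Proposition}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{Definition}[thm]{Definition}
\newtheorem{Assumption}[thm]{Assumption}

\title{Lagrangian torus fibrations with codimension 2 discriminant\\ on Calabi-Yau varieties}
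\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Evans and Mauri found a Lagrangian torus fibration with codimension 2 discriminant on one affine 3-fold, the negative vertex. We construct such fibrations, in every dimension, on:
\begin{itemize}
\item the symplectic completion of any smooth affine log Calabi-Yau variety with maximal boundary;
\item any polarised Calabi-Yau manifold which has a maximal degeneration.
\end{itemize}
The fibrations are continuous, they are smooth torus bundles away from the discriminant, and their singular fibres are isotropic. In dimension 3 the base is a manifold and the discriminant lies in a graph.
\end{abstract}

\section{Introduction}

According to Strominger, Yau and Zaslow \cite{SYZ}, a Calabi-Yau manifold close to a maximal degeneration should be fibred by special Lagrangian tori. In the limiting picture of Kontsevich and Soibelman \cite{KS}, the base is an affine manifold outside a set of codimension 2. If one drops the word ``special'', there remains a question in symplectic topology. Is the whole manifold fibred by Lagrangian tori, with singular fibres only in codimension 2?

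Evans and Mauri \cite{EM} answered this for the negative vertex \(\{z_1z_2=1+u_1+u_2\}\subset\CC^2\times(\CC^*)^2\). They drew an almost toric fibration on its link at infinity and coned it off with the Liouville flow, so that the skeleton became the central fibre. They expected continuous fibrations of this kind to exist on compact Calabi-Yau 3-folds.

In this paper we use skeleta as fibres over every cell of the base. We start from an analytic polyhedron \(\{|f_1|\le1,\dots,|f_N|\le1\}\). Each of its faces fibres over a torus, by the arguments of the \(f_i\), and the fibres are Stein. The skeleta of these Stein fibres sweep out isotropic sets, and a single Liouville flow assembles them into a fibration over the cone on the dual complex of the polyhedron. The discriminant has codimension 2 as soon as the Stein fibres of dimension one are annuli. We find polyhedra with this property by degenerating a Calabi-Yau variety to a union of toric varieties. This gives two results, valid in all dimensions:
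\begin{itemize}
\item The completion of a smooth affine log Calabi-Yau variety with maximal boundary has a conical Lagrangian torus fibration with codimension 2 discriminant (Theorem \ref{thm:affine}). For the negative vertex we recover a fibration over \(\RR^3\) which is singular only over a Y-graph.
\item A polarised Calabi-Yau manifold with a maximal degeneration has a Lagrangian torus fibration with codimension 2 discriminant (Theorem \ref{thm:compact}). For a simply-connected 3-fold, the base is \(S^3\) and the discriminant lies in a graph.
\end{itemize}
Neither result needs a toric embedding or an assumption of simple singularities. Our condition on the singular fibres is weaker than that of \cite{EM}: we show that they are covered by isotropic submanifolds, but not that they are stratified (Remark \ref{rmk:strat}).

Earlier global constructions depend on toric or affine combinatorics. Gross \cite{Gross} built a topological fibration of the quintic with trivalent discriminant, and Ruddat and Zharkov \cite{RZ} describe an extension to higher dimensions. Ruan \cite{Ruan} used gradient flows on toric hypersurfaces; these first produce a codimension 1 discriminant, which must then be modified. The Lagrangian fibrations of Casta\~no-Bernard and Matessi \cite{CBM} have codimension 1 discriminant near the negative vertices, as Joyce \cite{Joyce} predicted for special Lagrangian fibrations. We also recall an announcement by Mak, Matessi, Ruddat and Zharkov of a construction for toric hypersurfaces using Liouville flows, which we have not been able to compare with ours.

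For an arbitrary maximal degeneration, the results we know concern only part of the manifold. Nicaise, Xu and Yu \cite{NXY} showed that the non-archimedean SYZ fibration is an affinoid torus fibration outside codimension 2. Fern\'andez de Bobadilla and Pe{\l}ka \cite{FP} fibred a large region by Lagrangian tori. Li \cite{Li}, using work of Blum and Liu \cite{BL}, obtained special Lagrangian fibrations on regions of almost full volume. Groman's reconstruction of mirrors \cite{Groman} takes a singular Lagrangian fibration as part of its input.

Several ingredients below are borrowed. Coning by the Liouville flow comes from \cite{EM}, and the homogeneous functions \(\mu_i\) are modelled on those of Borman, Sheridan and Varolgunes \cite{BSV}. The creases which we smooth in Section \ref{sct:walls} are a simple case of the stitched fibrations of \cite{CBM}. Multigraded Rees algebras of log canonical places are the main tool of \cite{BL}.

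\subsection{Outline}
\begin{itemize}
\item In Section \ref{sct:setup}, we fix definitions and state the two theorems.
\item In Section \ref{sct:fibration}, we turn a Calabi-Yau polyhedron into a Lagrangian torus fibration, and work out the negative vertex.
\item In Section \ref{sct:dual}, we study the topology of the base.
\item In Section \ref{sct:existence}, we prove that Calabi-Yau polyhedra exist.
\item In Section \ref{sct:proofs}, we deduce the theorems. Two general lemmas are proved in the appendix.
\end{itemize}

\section{Definitions and setup}\label{sct:setup}

\subsection{Lagrangian torus fibrations}

\begin{Definition}[Isotropic set]
A compact subset of a symplectic \(2n\)-manifold is {\em isotropic} if, for every finite \(k\ge1\), it is contained in a countable union of isotropic submanifolds of class \(C^k\). In particular, its Hausdorff dimension is at most \(n\).
\end{Definition}

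\begin{Definition}[Lagrangian torus fibration]
Let \(B\) be a finite complex of simplices, or of simplicial cones, of pure dimension \(n\). Let \(\Delta\) be the union of its cells of dimension at most \(n-2\). A {\em Lagrangian torus fibration with codimension 2 discriminant} is a proper continuous surjection \(F\) from a symplectic \(2n\)-manifold to \(B\), with connected fibres, such that:
\begin{itemize}
\item \(B\setminus\Delta\) has a smooth structure for which \(F\) is a smooth submersion over \(B\setminus\Delta\), with Lagrangian tori as fibres;
\item the fibres over \(\Delta\) are isotropic.
\end{itemize}
\end{Definition}

\begin{Remark}\label{rmk:strat}
In \cite{EM}, singular fibres are required to be stratified spaces with isotropic strata. Ours are families of Stein skeleta with up to \(n-2\) parameters, and we do not prove that they can be stratified. For \(n\le3\) we can make each of them a finite disjoint union of smooth, injectively immersed, isotropic submanifolds, like the skeleton of a Morse Weinstein structure.
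\end{Remark}

\subsection{Calabi-Yau varieties}

\begin{Assumption}\label{ass}
Let \(X\) be a smooth complex variety, \(Y\subset X\) a reduced simple normal crossing divisor, and \(\Omega\) a section of \(K_X+Y\). We assume that this section has no zeros on \(X\setminus Y\), and that it is nonzero at some zero-dimensional stratum \(o\) of \(Y\). We consider two cases, with \(n\ge2\).
\begin{itemize}
\item[(A)] \(X\) is projective of dimension \(n\), there is an effective ample divisor with support \(Y\), and \(K_X+Y\) has Kodaira dimension zero. We write \(W=X\setminus Y\), and \(\overline W\) for its symplectic completion.
\item[(B)] \(\pi\colon X\to S\) is a projective morphism to a smooth affine curve, with connected \(n\)-dimensional fibres. It is smooth over \(S\setminus\{0\}\), and \(Y=\pi^{-1}(0)_{\mathrm{red}}\). We fix a line bundle \(L\) on \(X\) which is ample on the fibres \(X_t\), \(t\ne0\).
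\end{itemize}
\end{Assumption}

Case (A) is what we mean by an affine log Calabi-Yau variety with maximal boundary. It includes the complement of any simple normal crossing anticanonical divisor which has a zero-dimensional stratum and is the support of an effective ample divisor. In case (B), the condition at \(o\) says that the essential skeleton has dimension \(n\). It holds, after semistable reduction and shrinking \(S\), for any polarised family with trivial canonical bundles whose monodromy on \(H^n\) has a Jordan block of size \(n+1\); see \cite[Section 4.1]{NX}.

\begin{thm}\label{thm:affine}
In case (A) there is a Lagrangian torus fibration \(F\colon\overline W\to\Cone(\cD)\) with codimension 2 discriminant, and a complete Liouville flow \(\phi_t\) on \(\overline W\) with \(F\circ\phi_t=e^tF\). Here \(\cD\) is a closed orientable rational homology manifold with the rational homology of \(S^{n-1}\). If \(n=3\), the base is \(\RR^3\) and \(\Delta\) is a finite union of rays.
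\end{thm}

\begin{thm}\label{thm:compact}
In case (B), let \(t\ne0\) and let \(\omega\) be a K\"ahler form on \(X_t\) in the class \(c_1(L)\). There is a Lagrangian torus fibration \(F\colon(X_t,\omega)\to\cD\) with codimension 2 discriminant, where \(\cD\) is a closed orientable rational homology \(n\)-manifold. If \(n=3\), then \(\cD\) is a 3-manifold and \(\Delta\) is a graph; if also \(X_t\) is simply-connected, then \(\cD\cong S^3\).
\end{thm}

In both theorems the torus fibres are nonzero in rational homology, and for \(n\le3\) the singular fibres can be taken as in Remark \ref{rmk:strat}. The proofs are in Section \ref{sct:proofs}.

\subsection{Analytic polyhedra}

Let \(W\) be a Stein manifold of dimension \(n\ge2\). Let \(f_1,\dots,f_N\) be holomorphic functions such that \(P=\{|f_i|\le1\text{ for all }i\}\) is compact and connected. Put
\[x_i=\log|f_i|,\qquad\theta_i=\arg f_i,\qquad M_I=\{p\in P\ :\ x_i(p)=0\text{ for }i\in I\}.\]
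We call \(P\) {\em regular} if, for every \(I\), the \(df_i\) with \(i\in I\) are linearly independent over \(\CC\) along \(M_I\). Then \(P\) is a manifold with corners, and \(\theta_I=(\theta_i)_{i\in I}\colon M_I\to(S^1)^I\) is a fibre bundle, since it is a submersion on every boundary stratum.

A {\em face} is a connected component \(M\) of some \(M_I\). It is a {\em corner} if \(|I|=n\) and a {\em wall} if \(|I|=n-1\). A {\em page} of \(M\) is a connected component of a fibre of \(\theta_I|_M\). Pages are compact complex manifolds with corners, of dimension \(n-|I|\), with Stein interior. Hence every face contains a corner. Corners are finite covers of \((S^1)^n\), so they are tori.

\begin{Definition}[Dual complex]
Take a copy \(B_M\) of \([0,\infty)^I\) for each face \(M\subset M_I\). When \(M'\subset M\), identify \(B_M\) with a coordinate face of \(B_{M'}\). The resulting cone complex is \(B=\Cone(\cD(P))\), where \(\cD(P)\) is the {\em dual complex} of \(P\).
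\end{Definition}

\begin{Definition}[Calabi-Yau polyhedron]
A regular polyhedron is {\em Calabi-Yau} if \(W\) has a holomorphic volume form \(\Omega\) such that, on each corner \(M\subset M_I\), the function
\[J_I=\Big(\bigwedge_{i\in I}d\log f_i\Big)\Big/\Omega\]
takes values in a half-plane \(\{\operatorname{Re}(cz)>0\}\).
\end{Definition}

In particular, \(\int_M\Omega\ne0\) for each corner \(M\).

\begin{lem}\label{lma:annuli}
In a Calabi-Yau polyhedron, the pages of a wall \(M\) are annuli. Moreover \(M\) contains exactly two corners \(M^\pm\), one for each end of the annulus.
\end{lem}
\begin{proof}
Let \(A\) be a page of \(M\subset M_I\). The holomorphic 1-form \(\eta=\Omega/\bigwedge_{i\in I}d\log f_i\) on \(A\) has no zeros. On a boundary circle \(\{x_j=0\}\), the coordinate \(\theta_j\) increases in the direction of the boundary orientation, and \(\eta(\partial_{\theta_j})=\pm\ii/J_{I\cup\{j\}}\) stays in an open half-plane. The Poincar\'e-Hopf theorem gives \(\chi(A)=0\), so \(A\) is an annulus. Every corner of \(M\) meets \(A\). If both boundary circles lay in one corner, then \(\int_{\partial A}\eta\) would lie in an open half-plane, contradicting Stokes's theorem.
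\end{proof}

\begin{Definition}[Large polyhedron]\label{dfn:large}
We call \(P\) {\em large} if there are numbers \(\gamma_i>0\) with the following properties. The function \(\Phi_0=\max_i x_i/\gamma_i\) has compact sublevel sets, and at every point where \(\Phi_0\ge-1\), the \(df_i\) with \(x_i/\gamma_i\ge\Phi_0-1\) are linearly independent.
\end{Definition}

In this case a partition of unity gives a vector field \(\xi\) on \(W\) with
\begin{equation}\label{eq:xi}
\xi x_i>0\quad\text{wherever}\quad\Phi_0\ge-1\ \text{ and }\ x_i/\gamma_i\ge\Phi_0-1.
\end{equation}
The backward flow of \(\xi\) retracts \(W\) onto \(P\). So if \(W\) is connected, the connectedness of \(P\) is automatic.

\section{Fibrations from polyhedra}\label{sct:fibration}

\begin{Proposition}\label{prp:fibration}
Let \(P\) be a Calabi-Yau polyhedron. There is a Liouville manifold \((\hat P,\lambda)\), with flow \(\phi_t\), and a Lagrangian torus fibration \(F\colon\hat P\to B\) with codimension 2 discriminant such that \(F\circ\phi_t=e^tF\). If \(W\) is an affine variety and \(P\) is large, then \(\hat P\) is symplectomorphic to \(\overline W\).
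\end{Proposition}

The proof occupies Sections \ref{sct:potential}--\ref{sct:completion}. We write \(d^cu=-du\circ\ii\), so that \(d^cx_i=d\theta_i\). We write \(\rmax\) for a regularised maximum. It preserves strict plurisubharmonicity, its differential is a convex combination of the differentials of its arguments, and it ignores any argument which is at least \(1/16\) below the largest.

\subsection{A plurisubharmonic function}\label{sct:potential}

On a wall \(M\), let \(h\) be the function which is harmonic on each page and equals \(\pm1\) on \(M^\pm\). It is smooth, by elliptic regularity. It has no critical points on any page, because a page is conformally a flat cylinder. Choose a vector field \(\zeta_0\) tangent to the pages with \(\zeta_0h=1\), and put \(\zeta=h\zeta_0\). By compactness, we can fix \(\delta>0\) so small that:
\begin{itemize}
\item at each point of \(P\), the \(df_i\) with \(x_i\ge-\delta\) are linearly independent;
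\item on each wall \(M\subset M_I\), we have \(\zeta x_j>0\) wherever \(x_j\ge-\delta\) and \(j\notin I\).
\end{itemize}

\begin{lem}\label{lma:psi}
There is a strictly plurisubharmonic function \(\psi\) near \(P\) such that, on every wall, \(\psi=h^2/8\) near \(\{h=0\}\) and \(\zeta\psi>0\) where \(h\ne0\).
\end{lem}
\begin{proof}
Let \(\varphi\ge0\) be strictly plurisubharmonic. Let \(\kappa\) be a smooth convex nondecreasing function with \(\kappa=0\) on \((-\infty,-\delta]\) and \(\kappa(0)=1\). Put
\[\psi_0=\sum_i\kappa(x_i)-(n-\tfrac12)+\epsilon\varphi.\]
Locally on a wall, \(\psi_0=\kappa(x_j)-\frac12+\epsilon\varphi\) for some \(j\notin I\). So for small \(\epsilon\) we have \(\psi_0<-\frac14\) near \(\{h=0\}\), \(\psi_0>\frac14\) near the corners, and \(\zeta\psi_0>0\) wherever \(\psi_0\ge-\frac14\).

For each wall \(M\subset M_I\), extend \(h\) smoothly to a neighbourhood \(O_M\) of \(M\) in \(W\), and put
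\[\psi_M=\tfrac18h^2+K\sum_{i\in I}(|f_i|^2-1).\]
Since \(h^2\) is strictly subharmonic on pages, we can choose \(O_M\) so that \(\psi_M\) is strictly plurisubharmonic for all large \(K\). Shrink these neighbourhoods so that \(h^2<\frac32\) on \(\overline O_M\), that \(\overline O_M\cap M_I=M\), and that \(\psi_0>\frac14\) wherever two of the \(\overline O_M\) meet. Now take \(K\) so large that \(\psi_M<\psi_0-1\) on \(P\cap\partial O_M\).

Near \(P\), define \(\psi=\rmax(\psi_0,\psi_M)\) on each \(O_M\) and \(\psi=\psi_0\) elsewhere. The definitions agree on overlaps, where \(\psi_M<\frac3{16}\). On \(M\) we have \(\psi_M=h^2/8\ge0\), and \(\psi_0\) contributes only where \(\psi_0>-\frac14\). The lemma follows.
\end{proof}

\subsection{The Liouville form}

Given \(R>0\), choose a smooth curve \(\Gamma\) in the \((x,r)\)-plane which is the union of the ray \(\{0\}\times[R,\infty)\) and the graph of a function \(\rho\colon(-\infty,0)\to[0,R)\) satisfying
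\[\rho=0\text{ on }(-\infty,-\delta],\qquad\rho'\ge\rho^2.\]
This is possible for every \(R\). We include \((-\infty,0)\) as a point of \(\Gamma\), to allow for zeros of the \(f_i\). Let \(\chi\) be the primitive of \(\rho\) which vanishes for \(x\le-\delta\), and put \(\Psi_I=\psi+\sum_{j\notin I}\chi(x_j)\). For a face \(M\subset M_I\), define
\[E_M=\{(p,r)\in M\times\RR^N\ :\ (x_j(p),r_j)\in\Gamma\text{ for all }j\notin I\},\qquad
\lambda=d^c\psi+\sum_ir_i\,d\theta_i .\]
By regularity, \(E_M\) is a connected \(2n\)-manifold without boundary. We set \(\hat P=E_P\). The part of \(E_M\) where \(r_i>R\) for all \(i\in I\) is also an open subset of \(\hat P\).

\begin{lem}\label{lma:estimate}
The form \(\omega=d\lambda\) is symplectic. At a point where \(x_i=0\) exactly for \(i\in I'\), the Liouville field \(Z\) projects to the gradient of \(\Psi_{I'}\) along the page, for the K\"ahler form \(dd^c\Psi_{I'}\). Moreover
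\begin{equation}\label{eq:estimate}|Zr_i-r_i|\le C\quad\text{for all }i,\end{equation}
where \(C\) is independent of \(\Gamma\) and works for all functions \(C^2\)-close to \(\psi\).
\end{lem}
\begin{proof}
At such a point, the tangent space is \(\ker(dx_{I'})\oplus\RR^{I'}\), and
\[\omega=\sum_{i\in I'}dr_i\wedge d\theta_i+dd^c\Psi_{I'}.\]
This is nondegenerate, because \(dd^c\Psi_{I'}\) is nondegenerate on the complex subspace \(\ker(df_{I'})\).

Let \(v\) be the projection of \(Z\) to \(W\). Evaluating \(\iota_Z\omega=\lambda\) on \(\partial_{r_i}\) gives \(d\theta_i(v)=0\) for \(i\in I'\). So \(v\) is tangent to the page, and the same equation restricted to the page says that \(v\) is the stated gradient. Evaluating on \(\ii v\), and taking norms with respect to \(dd^c\psi\), we get
\[|v|^2\le d\psi(v)+\sum_{j\notin I'}\big(\rho(x_j)\,dx_j(v)-\rho'(x_j)\,dx_j(v)^2\big)\le d\psi(v)+N/4,\]
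where we used \(\rho'\ge\rho^2\). Thus \(|v|\) is bounded independently of \(\Gamma\).

If \(x_i<-\delta\), then \(Zr_i=r_i=0\). Otherwise, choose \(e\in TW\) with \(dx_k(e)=0\) and \(d\theta_k(e)=\delta_{ik}\) for all \(k\) such that \(x_k\ge-\delta\). By compactness we can take \(|e|\) uniformly bounded. Evaluating on \((e,0)\) gives \(Zr_i-r_i=d^c\psi(e)-dd^c\psi(v,e)\), which is bounded.
\end{proof}

We fix \(R=C+2\). The compact sets
\[K_I=\{p\in M_I\ :\ x_j<0\text{ and }\rho(x_j)\le C\text{ for all }j\notin I\}\]
are pairwise disjoint, and those with \(|I|\le n-2\) miss the walls. By a \(C^2\)-small change of \(\psi\) near these sets, we arrange that \(\Psi_I\) is real-analytic near \(K_I\) whenever \(|I|\le n-2\).

\subsection{The map to the base}\label{sct:map}

By \eqref{eq:estimate}, the Liouville flow \(\phi_t\) on \(E_M\) is complete, and the limits
\[\mu_i=\lim_{t\to\infty}e^{-t}\,r_i\circ\phi_t\]
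exist uniformly. For \(a\in\RR^I\), let \(\tau_a\) be translation of \(r_I\) by \(a\). Then \(\tau_a^*\lambda=\lambda+\sum a_id\theta_i\), so \(\tau_a\) is symplectic and \(\phi_t\tau_a=\tau_{e^ta}\phi_t\). The continuous map \(\mu=(\mu_i)\) therefore satisfies
\begin{equation}\label{eq:mu}
|\mu_i-r_i|\le C,\qquad\mu\circ\phi_t=e^t\mu,\qquad\mu\circ\tau_a=\mu+a.
\end{equation}
In particular \(\mu\) is proper. Put \(\Sigma_M=\mu^{-1}(0)\subset E_M\). The backward flow retracts \(E_M\) onto each compact set \(\{|\mu|\le\epsilon\}\), so their intersection \(\Sigma_M\) is nonempty and connected.

Take \(y\in\hat P\) and let \(I=\{i:\mu_i(y)>0\}\). Along the forward orbit of \(y\) we have \(r_i\to\infty\) for \(i\in I\), and \(r_j\le C\) for \(j\notin I\). So the orbit eventually lies over a single face \(M\subset M_I\). Define
\[F_0(y)=(\mu_i(y))_{i\in I}\in B_M.\]
The set \(\{\mu_i>R+C\text{ for }i\in I\}\subset E_M\) is forward invariant and is open in \(\hat P\). Flowing backwards, we identify the preimage under \(F_0\) of the open star of \(B_M\) with \(\{\mu_i>0\text{ for }i\in I\}\subset E_M\), preserving \(\lambda\) and \(\mu\). So this preimage is open. Since \(\mu\) is continuous and proper, so is \(F_0\). By \eqref{eq:mu}, the fibre over an interior point \(a\) of \(B_M\) is \(\tau_a(\Sigma_M)\).

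If \(M\) is a corner, then \(\lambda=\sum_{i\in I}(r_i+b_i)d\theta_i\) for smooth functions \(b_i\) on \(M\). Hence \(\mu_i=r_i+b_i\) and
\begin{equation}\label{eq:corner}\lambda=\sum_{i\in I}\mu_i\,d\theta_i.\end{equation}
So \(F_0\) is a smooth Lagrangian torus bundle over the interior of \(B_M\).

\subsection{Smoothing across the walls}\label{sct:walls}

Let \(M\subset M_I\) be a wall, and write \(E=E_M\), \(\Sigma=\Sigma_M\). A forward orbit in \(\Sigma\) projects to an ascending gradient line of \(\Psi_I\) which stays in \(K_I\). By Lemma \ref{lma:psi} and the choice of \(\delta\), the only critical points of \(\Psi_I\) on a page are its minima, along \(\{h=0\}\). Hence \(\Sigma\) lies over \(\{h=0\}\). There \(Z=\sum_{i\in I}(r_i+b_i)\partial_{r_i}\) for smooth functions \(b_i\) on \(\{h=0\}\subset M\), so
\[\Sigma=\{h=0,\ r_i=-b_i\text{ for }i\in I\}.\]
This is a closed \(n\)-manifold along which \(Z\), and therefore \(\lambda\), vanishes. Every backward orbit approaches it, by \eqref{eq:mu}. Lemma \ref{lma:cores}(2) identifies \((E,\lambda)\) with \(T^*\Sigma\) and its canonical form.

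The functions \(\theta_i\), \(i\in I\), are invariant under the flow, so they are pulled back from \(\Sigma\), and \(\tau_a\) is fibrewise translation by \(\sum a_id\theta_i\). Thus \(\{h=0\}\) is the subbundle of \(T^*\Sigma\) spanned by these \(d\theta_i\). Each point of its complement \(E^+\sqcup E^-\), where \(E^\pm=\{\pm h>0\}\), flows into the region over the corner \(M^\pm\).

Write \(\theta_\pm\) and \(\mu_\pm\) for the extra angle and the extra function \(\mu_j\) at \(M^\pm\). We extend \(\theta_\pm\) to \(E^\pm\) by invariance under the flow. It is also invariant under the \(\tau_a\), so it too is pulled back from \(\Sigma\). By \eqref{eq:corner},
\[\lambda=\sum_{i\in I}\mu_id\theta_i+\mu_\pm d\theta_\pm\quad\text{on }E^\pm.\]
It follows that \((\theta_I,\theta_\pm)\colon\Sigma\to(S^1)^n\) is a covering, so \(\Sigma\) is a torus. The forms \(d\theta_+\) and \(d\theta_-\) have opposite signs along the fibres of \(\theta_I\). Hence \(d\theta_+\) is cohomologous to a form \(\eta=\sum c_id\theta_i-c\,d\theta_-\) with constant coefficients and \(c>0\). The fibres of \(\mu\) on \(E\) are now the graphs of the closed 1-forms
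\begin{equation}\label{eq:forms}
\sum_{i\in I}a_id\theta_i+b\,\eta+\beta(a,b)\,(d\theta_+-\eta),\qquad(a,b)\in\RR^I\times\RR,
\end{equation}
where \(\beta(a,b)=\max(b,0)\). The coordinates \((a,b)\) record the cohomology class. They give a chart on the open star of \(B_M\) which is linear on each cone, and these charts define the smooth structure on \(B\setminus\Delta\).

It remains to smooth \(\beta\). Let \(\beta_0\) be a smooth convex function equal to \(\max(\cdot,0)\) outside \([-\frac12,\frac12]\). Where all \(a_i>0\), put \(w(a)=\epsilon/\sum_ia_i^{-1}\) and redefine
\[\beta(a,b)=w(a)\,\beta_0(b/w(a)).\]
The new \(\beta\) is Lipschitz and homogeneous of degree one, with \(0\le\partial_b\beta\le1\) and \(\partial_{a_i}\beta=O(\epsilon)\). It is unchanged outside \(O=\{\text{all }a_i>0,\ |b|<w(a)\}\).

At a point \(q\in\Sigma\), formula \eqref{eq:forms} is a map \(\RR^I\times\RR\to T_q^*\Sigma\). Its derivative, and the average of its derivative along any segment, is \(O(\epsilon)\)-close to one of the frames \((d\theta_I,(1-s)\eta+s\,d\theta_+)\) with \(s\in[0,1]\). These frames are uniformly nondegenerate. So for small \(\epsilon\) the map is a bi-Lipschitz homeomorphism, and it is a local diffeomorphism where all \(a_i>0\). The graphs of the new forms with \((a,b)\in O\) therefore foliate \(F_0^{-1}(O)\) smoothly by Lagrangian tori. We define \(F\) to be \((a,b)\) on these graphs.

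For small \(\epsilon\), the region \(O\) lies in the part of the open star where \(\mu_\pm<\frac12\min_{i\in I}\mu_i\). So the regions belonging to different walls are disjoint. We put \(F=F_0\) outside them. Since \(|F-F_0|=O(w)\), and \(w\to0\) at the boundary of \(B_M\), the map \(F\) is continuous and proper. It is homogeneous, and it is a smooth Lagrangian torus bundle over \(B\setminus\Delta\).

\subsection{The singular fibres}\label{sct:singular}

The fibres over \(\Delta\) are still the sets \(\tau_a(\Sigma_M)\), with \(M\subset M_I\) and \(|I|\le n-2\). A forward orbit in \(\Sigma_M\) projects to a gradient line of the real-analytic function \(\Psi_I\) on a page, and stays in \(K_I\). By {\L}ojasiewicz's theorem \cite{Loj}, the projection converges. By \eqref{eq:mu}, the compact set \(\Sigma_M\) projects injectively to \(M\), so the orbit itself converges. Lemma \ref{lma:cores}(1) shows that \(\Sigma_M\) is isotropic.

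\begin{Remark}\label{rmk:three}
If \(n\le3\), then \(|I|\le1\), so the pages form a family with at most one parameter. We can then perturb \(\psi\) generically instead of analytically, so that the critical points of \(\Psi_I\) on pages are nondegenerate, except for finitely many births and deaths. Orbits in \(\Sigma_M\) still converge. The stable set of a connected family of nondegenerate zeros is a smooth injectively immersed manifold, and that of a birth-death zero is a smooth injectively immersed half-space \cite[Section 9.2]{CE}. Hence \(\Sigma_M\) is a finite disjoint union of smooth manifolds. Since \(\Sigma_M\) is an isotropic set, Baire's theorem shows that \(\omega\) vanishes on a dense open subset of each of them, and so on all of it.
\end{Remark}

\subsection{Comparison with the completion}\label{sct:completion}

Suppose that \(W\) is affine and \(P\) is large. Take \(\xi\) as in \eqref{eq:xi} and assume that \(\delta\le\min\gamma_i\). Write \(\Psi=\Psi_\emptyset\). Then \(\xi\Psi=\xi\psi+\sum\rho(x_i)\,\xi x_i\). If \(C\) was chosen large enough, this is positive in the interior of \(P\) outside the compact set
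\[P'=\{x_i<0\text{ and }\rho(x_i)\le C+1\text{ for all }i\}.\]

Let \(\Phi\ge\Phi_0\) be a regularised maximum of the \(x_i/\gamma_i\). If the smoothing parameter is small enough, there is an \(\epsilon>0\) such that \(\Phi<-\epsilon\) on \(P'\) and \(\xi\Phi>0\) on \(\{\Phi\ge-\epsilon\}\). The function \(\Psi\) is bounded. So we can choose a convex increasing function \(k\) such that \(\Theta=k(\Phi)+\varphi\) satisfies:
\begin{itemize}
\item \(\Theta<\Psi-1\) on \(\{\Phi\le-\epsilon\}\), and \(\Theta>\Psi+1\) near \(\partial P\);
\item \(\xi\Theta>0\) on \(\{\Phi\ge-\epsilon\}\).
\end{itemize}
Let \(\tilde\Psi\) be \(\rmax(\Psi,\Theta)\) in the interior of \(P\) and \(\Theta\) elsewhere. This is an exhausting strictly plurisubharmonic function on \(W\). It equals \(\Psi\) near \(P'\), and has no critical points outside \(P'\).

Thus \(\hat P\) and the completion of \((W,d^c\tilde\Psi)\) both contain \((P',d^c\Psi)\). By \eqref{eq:estimate}, the Liouville field points outwards along \(\partial P'\), and in both manifolds every backward orbit enters \(P'\). The flows therefore identify the two manifolds. Finally, the completion of a Stein manifold is independent of the exhausting strictly plurisubharmonic function, up to exact symplectomorphism \cite[Propositions 11.8 and 11.22]{CE}. This proves Proposition \ref{prp:fibration}.\qed

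\subsection{Example: negative vertex}

Let \(W=\{z_1z_2=1+u_1+u_2\}\subset\CC^2\times(\CC^*)^2\) and \(\Omega=d\log z_1\wedge d\log u_1\wedge d\log u_2\). For large \(T\), consider
\[P=\{|z_1|,|z_2|\le T^2,\quad|u_1u_2|,|u_1^{-1}|,|u_2^{-1}|\le T\}.\]
On \(P\) we have \(|z_1z_2|\le3T^2\), so the facets \(|z_1|=T^2\) and \(|z_2|=T^2\) are disjoint. Near the first of them \((z_1,u_1,u_2)\) are coordinates, and similarly for the second. The form \(du_1\wedge du_2\) vanishes only where \(z_1=z_2=0\). This cannot happen when two of the last three bounds are nearly attained, because one of \(1,u_1,u_2\) then dominates the others. Also \(du_1\) and \(du_2\) never vanish, and \(d(u_1u_2)\) vanishes only where \(u_1u_2=\frac14\). So \(P\) is regular and large, and it is Calabi-Yau because \(J_I=\pm1\) on the corners. Its dual complex is a triangular bipyramid, whose poles correspond to \(z_1\) and \(z_2\).

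Near each polar facet \(M\), a 3-torus acts freely by rotating \((z_k,u_1,u_2)\). The strictly plurisubharmonic function
\[\varphi=\rmax\big(|z_1|^2+|z_2|^2,\ 2|z_1|^2-\tfrac12T^4,\ 2|z_2|^2-\tfrac12T^4\big)+|u_1|^2+|u_2|^2\]
is invariant there, and so we can take \(\psi\) to be invariant there. The moment map on \(E_M\) is homogeneous, so it equals \(\sum\mu_i[f_i]\), where \([f_i]\in\ZZ^3\) is the weight of \(f_i\). Hence \(F_0\) is the moment map of a free torus action over the star of the polar ray. Smoothing across the walls in \(M\) changes nothing, since the invariant cohomologous forms \(d\theta_+\) and \(\eta\) are equal. So \(F\colon\overline W\to\RR^3\) is singular only over the three equatorial rays, which form a Y-graph, as in \cite{EM}. We do not compare our central fibre with theirs.

\section{Dual complexes}\label{sct:dual}

\begin{Proposition}\label{prp:dual}
The dual complex of a Calabi-Yau polyhedron is a closed orientable rational homology manifold with the rational homology of \(S^{n-1}\).
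\end{Proposition}
\begin{proof}
A connected Stein manifold of dimension at least 2 has one end. So a page of dimension at least 2 has connected boundary, and the same holds for the face containing it. By induction on dimension, any two corners of a face \(M\) are joined by a chain of walls in \(M\). With Lemma \ref{lma:annuli}, this shows that \(\cD(P)\) and the links of its simplices are closed pseudomanifolds.

The torus fibres of \(F\) project to cycles homologous to the corners, on which \(\Omega\) has nonzero integral. They are therefore nonzero in rational homology, and can be oriented coherently. So \(B\setminus\Delta\) is orientable. It follows that \(\cD(P)\) and its links are orientable, and have one-dimensional top cohomology.

The two corners of a wall are homologous up to sign. So for \(f\) holomorphic near a face \(M\), the number
\[\operatorname{tr}_M(f)=\int_{M'}f\Omega\Big/\int_{M'}\Omega\]
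does not depend on the corner \(M'\subset M\). Let \(\iota\) be the inclusion of the interior \(P^\circ\) in \(P\), and consider the exact sequence of sheaves
\[0\to\iota_!\cO_{P^\circ}\to\cO|_P\to\bigoplus_{|I|=1}\cO|_{M_I}\to\bigoplus_{|I|=2}\cO|_{M_I}\to\cdots.\]
Each \(M_I\) has a basis of Stein neighbourhoods, so this resolution is acyclic by Cartan's Theorem B. Its complex of global sections thus computes \(H^q_c(P^\circ,\cO)\), which vanishes for \(q<n\) by Serre duality. The subcomplex of locally constant functions computes \(\tilde H^{q-1}(\cD(P);\CC)\), and the maps \(\operatorname{tr}_M\) split it off as a direct summand. Hence \(\cD(P)\) is a rational homology sphere.

Finally, a page \(A\) of a face \(M\subset M_I\) with \(|I|\le n-2\) is itself a Calabi-Yau polyhedron, for the volume form \(\Omega/\bigwedge_{i\in I}d\log f_i\). The link of the simplex of \(M\) is the quotient of \(\cD(A)\) by the monodromy of the bundle of pages, which acts through a finite group. So its reduced rational cohomology vanishes below the top degree.
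\end{proof}

\section{Existence of Calabi-Yau polyhedra}\label{sct:existence}

We treat the two cases of Assumption \ref{ass} together, and write \(d=\dim X\).
\begin{itemize}
\item In case (A), let \(V=W\) and \(\Omega_V=\Omega\), and let \(\cA=\cO(W)\), graded in degree \(m=0\).
\item In case (B), let \(V\) be the complement of the zero section in \(L^{-1}|_{X\setminus Y}\), and \(\Omega_V=\Omega\wedge d\log z\), where \(z\) is a fibre coordinate. Let \(\cA=\bigoplus_{m\ge0}H^0(X\setminus Y,mL)\). We shrink \(S\) so that it has a function \(t\) with divisor \(0\).
\end{itemize}
In both cases \(\cA\) is a finitely generated normal domain, and \(V\subset\Spec\cA\) has complement of codimension at least 2.

\subsection{Rees algebras}

Choose local coordinates at \(o\) which define the branches of \(Y\), and in case (B) trivialise \(L\) near \(o\). A homogeneous \(f\in\cA\) has a Laurent expansion at \(o\). For \(u\in\sigma:=\ZZ_{>0}^d\), let \(u(f)\) be the least value of \(u\) on the exponents which occur in it. Then
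\begin{equation}\label{eq:super}(u+u')(f)\ge u(f)+u'(f).\end{equation}

Choose a sequence \(X=X_1\leftarrow X_2\leftarrow\cdots\) of blow-ups of boundary strata lying over \(o\), such that each primitive \(u\in\sigma\) is eventually the order of vanishing along a boundary component. Each \(X_j\) satisfies Assumption \ref{ass}. Let \(U_j\) be the set of boundary components of \(X_j\) along which the form \(\Omega\) has a pole, viewed as valuations. These finite sets increase, and their union contains every primitive \(u\in\sigma\). Define
\[\cR_j=\bigoplus_{m\ge0,\ a\in\ZZ^{U_j}}\{f\in\cA_m\ :\ u(f)+a_u\ge0\text{ for all }u\in U_j\}\,s^a\ \subset\ \cA[s_u^{\pm1}:u\in U_j].\]
This ring is graded by \((m,a)\). By a {\em component of level \(j\)} we mean a prime \(\pp\subset\cR_j\) which is minimal over the ideal \((s_u:u\in U_j)\). Such primes are homogeneous. In case (B) we put \(b_u=u(t)\), so that \(g_0=ts^{-b}\) is a unit of \(\cR_j\).

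\begin{lem}\label{lma:rees}
Fix \(j\), and write \(U=U_j\) and \(\cR=\cR_j\).
\begin{enumerate}
\item \(\cR\) is a finitely generated normal domain. In case (A), there is a \(w\in\ZZ_{>0}^U\) with \(\langle w,a\rangle\ge0\) for every degree \(a\) occurring in \(\cR\).
\item The form \(\tilde\Omega=\Omega_V\wedge\bigwedge_ud\log s_u\) has divisor \(-\sum_u\dv s_u\) on \(\Spec\cR\).
\item For every component \(\pp\), the local ring \(\cR_\pp\) is regular, with the \(s_u\) as a regular system of parameters. In particular, \(\dim\cR/\pp=\dim V\).
\end{enumerate}
\end{lem}
\begin{proof}
We may assume that \(X=X_j\). Let \(G\sim K_X+Y\) be the zero divisor of the section \(\Omega\). Its components are the components of \(Y\) which are not in \(U\).

(1), case (A). Let \(H\) be an effective ample divisor with support \(Y\), and \(H'\sim_\QQ H\) a general \(\QQ\)-divisor. For small \(\epsilon\), the boundary \(Y-\epsilon H+\epsilon H'\) is big and klt. By \cite{BCHM}, the minimal model program for \(K_X+Y\) ends with a \(\QQ\)-factorial model \(X'\) on which \(G\) is semiample. As the Kodaira dimension is zero, the program contracts exactly the components of \(G\). So the graded pieces of \(\cR\) are the spaces \(H^0(X',\sum a_uY_u)\), where \(Y_u\) is the divisor of \(u\). Now \(X'\) is a klt Calabi-Yau pair with big boundary, so it is of Fano type and is a Mori dream space \cite[Corollary 1.3.2]{BCHM}. Hence \(\cR\) is finitely generated. For \(w_u\), take the degree of \(Y_u\) with respect to an ample class on \(X'\).

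(1), case (B). The divisor \(G\) is vertical and does not contain all of \(Y\). By \cite[Theorem 1.8]{Birkar}, a minimal model program over \(S\) contracts exactly \(G\), and ends with a \(\QQ\)-factorial dlt pair \((X',Y')\) with \(K_{X'}+Y'\sim0\). The graded pieces of \(\cR\) are the spaces \(H^0(X',mL+\sum a_uY_u)\). The pair \((X',Y'-\epsilon\dv t)\) is klt with trivial log canonical class, and these divisors are big over \(S\) when \(m>0\). By \cite[Corollary 1.1.9]{BCHM}, the part of \(\cR\) with degrees in a cone \(\{|a_u|\le cm\text{ for all }u\}\) is finitely generated, for any integer \(c\).

It suffices to show that, for large \(c\), this part generates \(\cR\) together with the \(s_u\) and \(g_0^{\pm1}\). Take \(0\ne f\in\cA_m\). For each component \(E\) of \(Y\), let \(b_E=\operatorname{ord}_Et\) and \(\nu_E=\operatorname{ord}_E(f)/b_E\). The horizontal part of \(\dv f\) is effective, so for \(H\) relatively ample on \(X\),
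\[\sum_{E'\ne E}(\nu_{E'}-\nu_E)\,b_{E'}\,(E'\cdot E\cdot H^{n-1})\le m\,(L\cdot E\cdot H^{n-1}).\]
Starting from a component where \(\nu_E\) is least and moving through the connected divisor \(Y\), we find that all differences \(\nu_{E'}-\nu_E\) are \(O(m)\). So when \(m>0\), any \(fs^a\in\cR\) is the product of a monomial in the \(s_u\), a power of \(g_0\), and an element with \(|a_u|\le cm\). When \(m=0\), the last factor can be taken in \(\cO(S)\).

Normality and (2). The ring \(\cR\) is the intersection of \(\cA[s^{\pm1}]\) with the valuation rings of the valuations \(\tilde u\) determined by \(\tilde u(fs^a)=u(f)+a_u\). So it is normal, and each prime divisor in \(\{\prod s_u=0\}\) is one of the \(\tilde u\). Now \(\tilde u\) is obtained by blowing up \(Y_u\times\{s_u=0\}\) in \(X\times\CC^U\), and in case (B) pulling back to the \(\CC^*\)-bundle. Hence \(\tilde\Omega\) has a simple pole along \(\tilde u\), and \(\tilde u(s_{u'})=\delta_{uu'}\). On \(V\times(\CC^*)^U\) it has no zeros or poles.

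(3). The form \(\tilde\Omega\) is logarithmic, so it has at most simple poles on any birational model. By (2), the pair \((\Spec\cR,\sum\dv s_u)\) is log canonical. Suppose that \(k\) Cartier divisors have log canonical sum and pass through a point of codimension at most \(k\). Then the codimension is \(k\), and their equations form a regular system of parameters there; see \cite[18.22 and 18.23]{Kollar} or \cite[Proposition 34]{dFKX}. Apply this at \(\pp\).
\end{proof}

\subsection{Toric components}

For a component \(\pp\) of level \(j\), let \(\Lambda(\pp)\) be the lattice generated by the degrees occurring in \(\cR_j/\pp\). The degree zero fractions of \(\cR_j/\pp\) form a field of transcendence degree \(\dim V-\operatorname{rank}\Lambda(\pp)\). We call \(\pp\) {\em toric} if this is zero. Equivalently, every graded piece of \(\cR_j/\pp\) has dimension at most one.

\begin{Proposition}\label{prp:toric}
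For some \(j\), all components of level \(j\) are toric.
\end{Proposition}

We first compare different levels. Let \(j<j'\) and \(U''=U_{j'}\setminus U_j\), and let \(\pp'\) be a component of level \(j'\). By Lemma \ref{lma:rees}(3), \(\pp'\) contains a unique prime \(\mathfrak q\) which is minimal over \((s_u:u\in U_j)\), and \(\mathfrak q\) contains no \(s_u\) with \(u\in U''\). Inverting these \(s_u\) turns \(\cR_{j'}\) into \(\cR_j[s_u^{\pm1}:u\in U'']\), and turns \(\mathfrak q\) into the extension of a component \(\pp\) of level \(j\). We say that \(\pp'\) {\em lies over} \(\pp\). This relation is transitive.

\begin{lem}\label{lma:degrees}
The degree of any homogeneous \(y\in\cR_{j'}\setminus\mathfrak q\) lies in \(\Lambda(\pp')+\ZZ_{\ge0}^{U''}\). Forgetting the coordinates in \(U''\) gives a surjection \(\Lambda(\pp')\to\Lambda(\pp)\).
\end{lem}
\begin{proof}
Work in \(\cR_{j'}/\mathfrak q\). Its local ring at \(\pp'\) has maximal ideal generated by the \(s_u\), \(u\in U''\). Let \(k\) be the order of \(y\) in this local ring. The ideal \(((s_u)^k:y)\) is homogeneous and is not contained in \(\pp'\). So there is a homogeneous equation \(zy=\sum_{|\beta|=k}z_\beta s^\beta\) with \(z\notin\pp'\). By the choice of \(k\), some \(z_\beta\notin\pp'\), and then \(\deg y=\deg z_\beta-\deg z+\beta\).

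For the second claim, note that the degrees occurring in \(\cR_{j'}/\mathfrak q\) project onto those occurring in \(\cR_j/\pp\).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:toric}]
Suppose not. By Lemma \ref{lma:degrees}, a non-toric component can only lie over non-toric components. By K\"onig's lemma there is an infinite sequence of non-toric components \(\pp_j\), each lying over the previous one. The ranks of the \(\Lambda(\pp_j)\) are eventually constant. From then on the projections identify these lattices with a single lattice \(\Lambda\), and we consider only such \(j\).

Each coordinate \(a_u\) defines an element \(\ell(u)\in\Lambda^*=\operatorname{Hom}(\Lambda,\ZZ)\). We extend \(\ell\) from primitive vectors to all of \(\sigma\) by homogeneity. If \(fs^a\in\cR_j\setminus\pp_j\) is homogeneous of degree \(\alpha\in\Lambda\), then
\begin{equation}\label{eq:support}
\ell(u)(\alpha)\le-u(f)\quad\text{for all }u\in\sigma,\quad\text{with equality on the rays of }U_j.
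\end{equation}
Indeed, equality holds for \(u\in U_j\) because \(fs^a\) is not divisible by \(s_u\). The inequality for \(u\in U_{j'}\setminus U_j\) is Lemma \ref{lma:degrees}, applied to \(y=fs^a\prod_{u\in U''}s_u^{-u(f)}\).

Let \(Q_j\subset\Lambda^*\) be the monoid of functionals which are nonnegative on all degrees occurring in \(\cR_j/\pp_j\). It is finitely generated and saturated, and \(Q_j\cap-Q_j=0\). Also \(Q_j\subset Q_{j+1}\). We can therefore choose a total order on the group \(\Lambda^*\) for which every \(Q_j\) is nonnegative. Given \(b,e\in\sigma\), take \(j\) so that both lie on rays of \(U_j\). By \eqref{eq:super} and \eqref{eq:support},
\[q\ell(b)+\ell(e)-\ell(qb+e)\in Q_j\quad\text{for all }q\ge1.\]
Lemma \ref{lma:convex} now gives linearly independent \(c_1,\dots,c_d\in\sigma\) whose sum \(c\) satisfies \(\ell(c)=\sum\ell(c_i)\).

Take \(j\) so that \(c\) and all the \(c_i\) lie on rays of \(U_j\). Let \(fs^a\in\cR_j\setminus\pp_j\) have degree \(\alpha\). By \eqref{eq:support}, \(c(f)=\sum c_i(f)\). So an exponent of \(f\) which minimises \(c\) minimises every \(c_i\), and \(c_i\) takes the value \(-\ell(c_i)(\alpha)\) on it. There is thus exactly one such exponent, and it depends only on \(\alpha\). If \(f's^a\) is a second such element of degree \(\alpha\), then \(c(f-zf')>c(f)\) for some \(z\in\CC\). Then \((f-zf')s^a\) is divisible by the variable \(s_u\) belonging to the ray of \(c\), so it lies in \(\pp_j\). Hence \(\pp_j\) is toric, a contradiction.
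\end{proof}

\subsection{The polyhedra}

In case (B), we apply the definitions of Section \ref{sct:setup} to the part \(W\) of \(V\) lying over one fibre \(X_t\), with the volume form \(\Omega_V/d\log t\). This is an affine cone without its vertex, and we ask that the polyhedron become compact when the vertex is added.

\begin{Proposition}\label{prp:exist}
In case (A), \(W\) contains a large Calabi-Yau polyhedron. In case (B), for some \(t\ne0\), the punctured cone over \(X_t\) contains a Calabi-Yau polyhedron defined by homogeneous functions of degrees \(m_i\ge1\).
\end{Proposition}
\begin{proof}
Take \(\cR=\cR_j\) as in Proposition \ref{prp:toric}. Choose nonzero homogeneous elements \(g_i=f_is^{a_i}\), \(1\le i\le N\), which generate \(\cR\) together with the \(s_u\). In case (B) we also allow \(\cO(S)\) and \(g_0^{\pm1}\) as generators, and take the \(f_i\) of positive degree. Let \(w\) be as in Lemma \ref{lma:rees} in case (A), and \(w=(1,\dots,1)\) in case (B).

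Choose \(\epsilon_i\in(0,\epsilon)\) such that \(1,\epsilon_1,\dots,\epsilon_N\) are linearly independent over \(\QQ\); here \(\epsilon\) is small and will be fixed below. Put
\[\gamma_i=\langle w,a_i\rangle+\epsilon_i,\qquad P_T=\{p\in W\ :\ |f_i(p)|\le T^{\gamma_i}\text{ for }1\le i\le N\}.\]
In case (B), \(W\) lies over the point near \(0\in S\) where \(t=T^{-\langle w,b\rangle}\). In that case we put \(f_0=t\), \(\gamma_0=-\langle w,b\rangle\) and \(\epsilon_0=0\), and we add the index \(0\) to every set \(I\) below. In both cases the \(\gamma_i\) are linearly independent over \(\QQ\). The compactness condition holds because the \(f_i\) generate the coordinate ring. We show that \(P_T\) works for large \(T\).

{\bf Regularity.} By generic smoothness, there is a nonzero polynomial which vanishes on the image of the locus where \(f_I\colon V\to\CC^I\) is not a submersion. Its monomials have distinct \(\gamma\)-weights. So for large \(T\), one monomial dominates the sum of the others wherever the ratios \(|f_i|/T^{\gamma_i}\), \(i\in I\), lie in a fixed compact subset of \((0,\infty)\). Hence \(P_T\) is regular. In case (A) all \(\gamma_i>0\), and the same statement for all larger values of \(T\) says that \(P_T\) is large. In case (B), \(P_T\) is connected because it is invariant under scaling towards the vertex.

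{\bf Functions of degree zero.} Embed \(P_T\) in \(\Spec\cR\) by setting \(s_u=T^{-w_u}\). On \(P_T\) we then have \(|s_u|\le T^{-1}\) and \(|g_i|\le T^{\epsilon_i}\), and any remaining generators are bounded. On \(M_I\) we have \(|g_i|=T^{\epsilon_i}\) for \(i\in I\).

Put \(g_I=\prod_{i\in I}g_i\), and let \(q\in\cR[g_I^{-1}]\) have degree zero. Since the components are toric, \(q\) is a constant \(q(\pp)\) on each component \(\pp\) with \(g_I\notin\pp\). By the Nullstellensatz, for large \(k\) there is an identity
\[g_I^k\prod_{\pp\not\ni g_I}(q-q(\pp))^{k'}=\sum_us_uq_u,\qquad k'\ge1,\quad q_u\in\cR.\]
On \(M_I\), the right-hand side is \(O(T^{-1+c\epsilon})\), with \(c\) depending only on the identity, while \(|g_I|\ge1\). So if \(\epsilon\) is small, then
\begin{equation}\label{eq:limit}
q|_{M_I}\text{ approaches the finite set }\{q(\pp):g_I\notin\pp\}\text{ uniformly as }T\to\infty.
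\end{equation}
(If that set is empty, then \(M_I\) is empty for large \(T\).) We use this for one function \(q\) for each \(I\), chosen independently of the \(\epsilon_i\), so a single \(\epsilon\) suffices.

{\bf Corners.} Let \(|I|=\dim V\). Suppose first that the degrees of the \(g_i\), \(i\in I\), satisfy a nontrivial integral relation with coefficients \(k_i\). Take \(q=\prod g_i^{k_i}\). The values \(q(\pp)\) are nonzero. But on \(M_I\) we have \(|q|=T^{\sum k_i\epsilon_i}\), and the exponent is nonzero (in case (B), note that \(\deg g_0\ne0\)). By \eqref{eq:limit}, \(M_I\) is empty for large \(T\).

Suppose now that the degrees are independent. Take \(q=J_I=\bigwedge_{i\in I}d\log f_i/\Omega_V\), which has degree zero. We have
\[\bigwedge_{i\in I}dg_i\wedge\bigwedge_uds_u=g_IJ_I\cdot\Big(\prod_us_u\Big)\tilde\Omega .\]
By Lemma \ref{lma:rees}(2) and normality, \(g_IJ_I\in\cR\). If \(g_I\notin\pp\), then the \(g_i\) are algebraically independent modulo \(\pp\), because their degrees are independent. By Lemma \ref{lma:rees}(3), the \(g_i\) and \(s_u\) are then \'etale coordinates at the generic point of \(\pp\), so \(J_I(\pp)\ne0\). A corner is connected, so by \eqref{eq:limit} the function \(J_I\) maps it into a small disc about one of these nonzero numbers. This is the Calabi-Yau condition.
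\end{proof}

\section{Proofs of the theorems}\label{sct:proofs}

\subsection{Proof of Theorem \ref{thm:affine}}

Combine Propositions \ref{prp:exist}, \ref{prp:fibration} and \ref{prp:dual}. When \(n=3\), the links in \(\cD\) are circles, so \(\cD\) is a closed orientable surface with \(b_1=0\). It is therefore a 2-sphere, and its cone is \(\RR^3\). The torus fibres are nonzero in homology by the proof of Proposition \ref{prp:dual}, and Remark \ref{rmk:three} describes the singular fibres for \(n\le3\).\qed

\subsection{Proof of Theorem \ref{thm:compact}}

By Moser's theorem, the symplectomorphism type of \((X_t,\omega)\) does not depend on \(t\ne0\) or on \(\omega\). So we may take \(t\) and \(P\) from Proposition \ref{prp:exist}. The circle acts freely on the \((n+1)\)-dimensional punctured cone \(W\), rotating \(f_i\) with speed \(m_i\).

We carry out Sections \ref{sct:potential}--\ref{sct:singular} invariantly under this action. For \(\varphi\) we take the squared norm of a Hermitian metric on \(L^{-1}\) whose curvature is a negative multiple of \(\omega\). The functions \(h\) are invariant, and their extensions and the analytic approximations can be averaged. We ignore the face \(I=\emptyset\) and the fibre over the cone point. All other steps, including the estimate \eqref{eq:estimate}, involve only a compact part of \(W\). Near the vertex, \(\lambda=\epsilon\,d^c\varphi\) and \(Z\) is half of the radial field, so the flow is still complete. We obtain an invariant map \(F\colon\hat P\to\Cone(\cD)\), where \(\cD=\cD(P)\).

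Let \(H\) be the moment map obtained by evaluating \(\lambda\) on the generator of the action. On each \(E_M\) it satisfies \(H\circ\phi_t=e^tH\), and it differs from \(\sum m_ir_i\) by a bounded function. Hence
\[H=\sum_im_i\mu_i.\]
On the graph of an invariant closed 1-form as in \eqref{eq:forms}, \(H\) is a constant determined by the cohomology class. So \(H\) is also the pullback by \(F\) of the function \(\sum m_ia_i\) on \(\Cone(\cD)\), where the \(a_i\) are the cone coordinates.

Since the action is free, \(H\) has no critical points. On \(\hat P\) it is nonnegative, hence positive, and it tends to infinity with \(r\). So for small \(c>0\), the level \(\{H=c\}\) lies near the vertex, where it is a level set of \(\varphi\). Its quotient by the circle is \(X_t\), with a positive multiple of \(\omega\) as reduced form. Therefore \(F\) descends to a continuous surjection with connected fibres
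\[X_t=\{H=c\}/S^1\longrightarrow\Big\{\sum m_ia_i=c\Big\}\cong\cD.\]

Outside the \((n-2)\)-skeleton, this is a smooth bundle of Lagrangian \(n\)-tori. They are nonzero in rational homology, because their preimages in the circle bundle are. Any other fibre is \(\tau_a(\Sigma_M)/S^1\). The translation \(\tau_a\) identifies it symplectically with the subset \(\Sigma_M/S^1\) of the reduced space \((E_M\cap\{H=0\})/S^1\). The Liouville form and its flow descend to this space, and forward orbits in \(\Sigma_M/S^1\) converge. So the fibre is isotropic by Lemma \ref{lma:cores}(1). If \(n\le3\), then after dividing by the circle the relevant pages form families with at most one parameter, and Remark \ref{rmk:three} applies.

The pages of faces with \(I\ne\emptyset\) lie in closed subvarieties of the affine cone which miss the vertex, so their interiors are Stein. The proof of Proposition \ref{prp:dual} therefore shows that \(\cD\) is orientable and that its links are rational homology spheres. For \(n=3\) the vertex links are 2-spheres, so \(\cD\) is a closed 3-manifold. Since the fibres are connected, \(\pi_1(X_t)\to\pi_1(\cD)\) is surjective. If \(X_t\) is simply-connected, Perelman's theorem gives \(\cD\cong S^3\).\qed

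\begin{Remark}
We have not identified \(\cD\) with the essential skeleton. Nor do we claim that the singular fibres have the simple types of \cite{Gross}. As the negative vertex shows, the fibration may also be smooth over some cells of \(\Delta\).
\end{Remark}

\appendix
\section{Liouville flows and convex functions}

\begin{lem}\label{lma:cores}
Let \((E,\lambda)\) be an exact symplectic manifold whose Liouville field \(Z\) is complete, and let \(\Sigma\subset E\) be compact and invariant under the flow.
\begin{enumerate}
\item If every forward orbit in \(\Sigma\) converges, then \(\Sigma\) is isotropic.
\item If \(\Sigma\) is a Lagrangian submanifold along which \(Z\) vanishes, and every backward orbit approaches \(\Sigma\), then \((E,\lambda)\) is isomorphic to \(T^*\Sigma\) with its canonical form.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Fix \(k\), and take a Darboux chart centred at a zero of \(Z\). Write \(\lambda=\lambda_1+dG\), where \(\lambda_1\) has linear coefficients and \(G\) vanishes to third order. Cut \(G\) off outside a small ball. This gives a Liouville field on \(\RR^{2n}\) which equals \(Z\) near the origin and is a \(C^1\)-small perturbation of a linear field.

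Choose \(\gamma\in(0,\frac12)\) with \(k\gamma\) smaller than every positive real part of an eigenvalue of that linear field. By the centre-stable manifold theorem \cite[Theorem 5.1]{HPS}, the points whose forward orbits are \(O(e^{\gamma t})\) form an invariant \(C^k\) submanifold, and its tangent vectors also grow like \(O(e^{\gamma t})\). For two such vectors \(v,v'\) we get \(e^t\omega(v,v')=O(e^{2\gamma t})\), so this submanifold is isotropic.

Thus each zero of \(Z\) has a neighbourhood in which all forward orbits that never leave lie in one isotropic \(C^k\) submanifold. Finitely many such neighbourhoods cover the zeros in \(\Sigma\). The images of the corresponding submanifolds under \(\phi_{-1},\phi_{-2},\dots\) cover \(\Sigma\).

(2) This is classical. At a point of \(\Sigma\), the linearisation \(D\) of \(Z\) kills \(T\Sigma\) and satisfies \(\omega(Dv,v')+\omega(v,Dv')=\omega(v,v')\). So it induces the identity on the normal bundle. By the linearisation theorem for such Euler-like vector fields (see \cite{Meinrenken}), there is an open embedding of the normal bundle in \(E\) which carries the Euler field to \(Z\). It is onto, since all backward orbits approach \(\Sigma\). On the normal bundle, \(\lambda\) is homogeneous of degree one and vanishes on the Euler field, so it is the pullback of the canonical form by a bundle map to \(T^*\Sigma\). This map is an isomorphism because \(d\lambda\) is nondegenerate.
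\end{proof}

The next lemma is in the spirit of the criterion of Kedlaya and Tynan \cite{KT} for a convex function with integral values to be polyhedral.

\begin{lem}\label{lma:convex}
Let \(\Xi\) be a totally ordered lattice and \(\sigma=\ZZ_{>0}^d\). Let \(\ell\colon\sigma\to\Xi\) satisfy \(\ell(qu)=q\ell(u)\) for all \(q\ge1\). Suppose that for all \(b,e\in\sigma\), the elements
\[g_q=q\ell(b)+\ell(e)-\ell(qb+e),\qquad q\ge1,\]
lie in a finitely generated monoid \(Q\subset\Xi_{\ge0}\), which may depend on \(b\) and \(e\). Then \(\ell\) is additive on the lattice points of some nonempty open convex cone.
\end{lem}
\begin{proof}
Taking \(q=1\) shows that \(\ell\) is subadditive. Let \(\Xi=\Xi_0\supset\Xi_1\supset\dots\supset\Xi_p=0\) be the chain of convex subgroups, so that each \(\Xi_i/\Xi_{i+1}\) embeds in \(\RR\) as an ordered group. We show by induction on \(i\) that \(\ell\) is additive modulo \(\Xi_i\) on some open convex cone. For \(i=0\) there is nothing to prove. Suppose that it holds for \(i\) on the cone \(\tau\), and let \(b,e\) be lattice points of \(\tau\).

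The elements \(g_q\) lie in \(Q\cap\Xi_i\), and they are nondecreasing by subadditivity. Choose \(q_0\) with \(q_0b-e\in\tau\). Since \((q+q_0)\ell(b)\le\ell(qb+e)+\ell(q_0b-e)\), we have
\[g_q\le\ell(e)+\ell(q_0b-e)-q_0\ell(b)\in\Xi_i.\]
As \(\Xi_i\) is convex, \(Q\cap\Xi_i\) is generated by those generators of \(Q\) which lie in \(\Xi_i\). Its image in \(\Xi_i/\Xi_{i+1}\) is a finitely generated monoid of nonnegative real numbers, so it has only finitely many elements below any bound. Hence \(g_q\) is eventually constant modulo \(\Xi_{i+1}\). In other words, for large \(q\), the vector \(c=qb+e\) satisfies
\[\ell(b+c)\equiv\ell(b)+\ell(c)\pmod{\Xi_{i+1}}.\]

Start from any lattice point \(c_1\in\tau\), and apply this repeatedly with \(b=c_1+\dots+c_k\) and \(e\) outside the span of \(c_1,\dots,c_k\). We obtain linearly independent \(c_1,\dots,c_d\) whose sum \(c\) satisfies \(\ell(c)\equiv\sum\ell(c_k)\).

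Now work in the ordered group \(\Xi/\Xi_{i+1}\). Let \(y=\sum y_kc_k\) with integers \(0<y_k<m\). Then
\[m\sum\ell(c_k)=\ell(mc)\le\ell(y)+\ell(mc-y)\le\sum y_k\ell(c_k)+\sum(m-y_k)\ell(c_k).\]
The two ends are equal, so \(\ell(y)=\sum y_k\ell(c_k)\). By homogeneity, \(\ell\) is additive modulo \(\Xi_{i+1}\) on the open cone spanned by the \(c_k\).
\end{proof}

\end{document}
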